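\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\lcp}{\mathrm{lcp}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\Patrascu}{P\v{a}tra\c{s}cu}

\begin{document}
\title{Reporting Intersections of Three-Dimensional Boxes in Optimal Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an optimal algorithm for the box intersection problem in three dimensions.

Our algorithm reports all $k$ intersecting pairs among $n$ axis-parallel boxes in $O(n\log n+k)$ time and $O(n)$ space. It is deterministic, runs on the word RAM, and accesses the coordinates only through comparisons. This running time has been known for rectangles in the plane since 1980 (Bentley and Wood). In three dimensions the classical bound is $O(n\log^2 n+k)$ (Six and Wood, 1982), and the best bound even for deciding whether two of the boxes intersect was $O(n\log^{4/3}n)$ (Chan and \Patrascu, 2010).

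The same method counts the intersecting pairs in $O(n\log n)$ time and solves offline three-dimensional orthogonal range reporting and range emptiness in optimal time. In every fixed dimension $d\ge 3$ it reports the intersecting pairs in $O(n\log n\,(\log n/\log\log n)^{d-3}+k)$ time and linear space.
\end{abstract}

\section{Introduction}
\label{sec:intro}
Finding the intersecting pairs in a set of axis-parallel boxes is one of the oldest problems of computational geometry~\cite{BW80,SW82,EO85}. It is also a common first step in collision detection, where objects are replaced by their bounding boxes~\cite{ZE02}. The input is a set of $n$ closed boxes in $\R^d$. The \emph{reporting} problem asks for the list of all $k$ intersecting pairs, the \emph{counting} problem asks for the number $k$, and the \emph{detection} problem asks which boxes intersect at least one other box. If the input consists of points and query boxes, and only point--box pairs are of interest, then reporting and detection become offline orthogonal range reporting and offline orthogonal range emptiness.

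We solve the three-dimensional reporting problem in $O(n\log n+k)$ time, and the counting and detection problems in $O(n\log n)$ time. Deciding whether $n$ numbers are distinct takes $\Omega(n\log n)$ comparisons or algebraic tests~\cite{BenOr83}. Hence these bounds are optimal for algorithms that access the coordinates in this way.

\paragraph{Box Intersection.}
Table~\ref{tab:results} compares our bounds with earlier ones. Bentley and Wood~\cite{BW80} solved the planar reporting problem in optimal $O(n\log n+k)$ time. Six and Wood~\cite{SW82} obtained $O(n\log^{d-1}n+k)$ time in $d$ dimensions, and Edelsbrunner and Overmars~\cite{EO85} achieved the same time with linear space. Zomorodian and Edelsbrunner~\cite{ZE02} developed a practical algorithm along these lines.

Word-level parallelism removes a part of one logarithmic factor. Chan and \Patrascu~\cite{CP10} answer $n$ offline range counting queries in $O(n\log^{d-2+1/d}n)$ time. By inclusion--exclusion, their algorithm solves our counting and detection problems within the same bound, which is $O(n\log^{4/3}n)$ for $d=3$. To our knowledge, no faster algorithm has been published even for testing whether $n$ boxes in $\R^3$ are pairwise disjoint.

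Chan, Larsen, and \Patrascu~\cite{CLP11} achieved $O(n\log n+k)$ expected time for a related problem, offline four-dimensional dominance reporting; a deterministic algorithm followed in~\cite{ACT14}. Intersection of three-dimensional boxes is a six-dimensional dominance problem, for which their bound is $O(n\log^3n+k)$. Their data structure for three-dimensional range reporting has fast queries, but its space bound of $O(n\log^{1+\eps}n)$ words already exceeds our running time.

\begin{table}[tb]
\centering
\small
\begin{tabular}{|l|l|c|c|}\hline
Ref. & Problem & Time, $d=3$ & Time, $d\ge 4$\\\hline
\cite{SW82,EO85} & reporting & $O(n\log^2n+k)$ & $O(n\log^{d-1}n+k)$\\
\cite{CP10} & counting, detection & $O(n\log^{4/3}n)$ & $O(n\log^{d-2+1/d}n)$\\\hline
New & reporting & $O(n\log n+k)$ & $O(n\log^{d-2}n/(\log\log n)^{d-3}+k)$\\
New & counting, detection & $O(n\log n)$ & $O(n\log^{d-2}n/(\log\log n)^{d-3})$\\\hline
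\end{tabular}
\caption{Algorithms for box intersection. Counting refers to the total number of pairs; the algorithm of~\cite{CP10} also yields a separate count for every box, and ours does not.}
\label{tab:results}
\end{table}

\paragraph{Our Approach.}
We start from the usual decomposition by range trees of degree $\log^{\eps}n$ on the $x$- and $y$-coordinates; see e.g.~\cite{ABR00,JMS04}. A level $i$ of the first tree and a level $j$ of the second tree define a subproblem, which we call the \emph{site} $(i,j)$. Every site requires its own ordering of the input. There are $\Theta((\log n/\log\log n)^2)$ sites, so we have much less than constant time per box at each site.

As in~\cite{CP10} and in the fast constructions of wavelet trees~\cite{BGKS15,MNV16}, we pack many short records into a word and reorder them with table look-ups. The difficulty is that a short record soon runs out of information. Suppose that we write down $L$ bits of each coordinate and carry them through an $L\times L$ square of binary tree levels. Over all squares this costs $n(\log n/L)^2(1+L^3/\log n)$, which is $\Omega(n\log^{4/3}n)$ for every $L$.

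Our records hold only one digit of each coordinate, and the two digits travel in different directions. The $i$-th digit of $x$ is needed only at the sites $(i,\cdot)$, and the $j$-th digit of $y$ only at the sites $(\cdot,j)$. At the site $(i,j)$ the $y$-digits tell us how to reorder the $x$-digits for $(i,j+1)$, while the $x$-digits tell us how to reorder the $y$-digits for $(i+1,j)$. Thus every interior site receives its data from two neighbors.

Such records do not identify the boxes that they belong to. Compact range searching structures face the same issue, and recover the identity of a point only when it is needed for the answer~\cite{Chazelle88,CLP11,Nekrich20}. We follow this principle in an offline form. Two scans of the anonymous records determine exactly which of them take part in an intersection at the current site. We attach short tokens to these records, let the tokens travel with them, and decode the tokens in batches.

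In what follows the dimension $d$ is a constant and $n$ is larger than a constant that depends on $d$. We work in the word RAM with words of $\Theta(\log n)$ bits. Coordinates may be arbitrary reals, since they are only compared. Space is measured in words and does not include the write-only output. Boxes may be degenerate. To cover all variants at once, we assume that two subsets $\cA$ and $\cB$ of the input are given, and we call $(A,B)\in\cA\times\cB$ an \emph{intersecting pair} if $A$ and $B$ are different members of the input and $A\cap B\ne\emptyset$. If both subsets are the whole input, then every unordered pair is found twice and we keep one copy. For range searching, $\cA$ is the set of queries and $\cB$ is the set of points.

Sections~\ref{sec:sites}--\ref{sec:report} deal with $d=3$. We define the sites in Section~\ref{sec:sites} and show in Section~\ref{sec:traverse} how to visit all of them in $O(n\log n)$ time. Detection and counting are treated in Section~\ref{sec:detect}, and reporting in Section~\ref{sec:report}. Section~\ref{sec:higher} extends the results to higher dimensions. Two lemmas about table look-ups are proved in the appendix.

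\section{Grid of Sites}
\label{sec:sites}
We use the parameters
\[
w=\lceil\log_2 (2n)\rceil,\qquad
s=\left\lceil\frac{\log_2 w}{4(d-1)}\right\rceil,\qquad
\beta=2^s,\qquad
h=\lceil w/s\rceil .
\]
Thus $h=O(w/\log w)$ and $\beta^{2(d-1)}=O(\sqrt w)$. An integer $0\le a<2n$ is viewed as a string of $sh$ bits, and also as a string of $h$ digits $a_0,\ldots,a_{h-1}$ in base $\beta$, most significant first. We write $\lcp(a,a')$ for the length, in bits, of the longest common prefix of $a$ and $a'$. For strings of $O(w)$ bits it can be found in $O(1)$ time with an exclusive-or and a table of size $o(n)$. We often use the fact that radix sort orders $O(n)$ keys of $O(w)$ bits in $O(n)$ time.

\paragraph{Selectors.}
A \emph{selector} consists of an integer with $h$ digits, called its \emph{anchor}, and a sequence $I_0,\ldots,I_{h-1}$ of possibly empty intervals of $\{0,\ldots,\beta-1\}$. Two selectors \emph{meet at level $i$} if their anchors have the same first $i$ digits and their intervals $I_i$ intersect.

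A value $v$ is represented by the selector with anchor $v$ and $I_i=\{v_i\}$ for all $i$. An open interval $(a,a')$ with $a<a'$ is represented by two selectors. Let $l$ be the smallest index with $a_l\neq a'_l$. The \emph{left} selector has anchor $a$, the \emph{right} selector has anchor $a'$, and their intervals are
\[
I_i^{\mathrm{left}}=\begin{cases}
\emptyset & \text{if } i<l,\\
\{c: a_l<c<a'_l\} & \text{if } i=l,\\
\{c: c>a_i\} & \text{if } i>l,
\end{cases}
\qquad
I_i^{\mathrm{right}}=\begin{cases}
\emptyset & \text{if } i\le l,\\
\{c: c<a'_i\} & \text{if } i>l.
\end{cases}
\]
Each of these selectors is stored in $O(1)$ words, from which any $I_i$ is computed in $O(1)$ time. The next lemma is the standard canonical decomposition in this notation.

\begin{lemma}
\label{lem:selector}
If $a<v<a'$, then the selector of $v$ meets exactly one of the two selectors of $(a,a')$, and does so at exactly one level. Otherwise it meets neither of them.
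\end{lemma}
\begin{proof}
The interval $I_i$ of a left or right selector never contains the digit in position $i$ of its anchor. Hence a meeting is possible only at the first position where $v$ differs from that anchor. It follows that $v$ meets the left selector at level $l$ iff $v$ shares the first $l$ digits with $a$ and $a_l<v_l<a'_l$. It meets the left selector at a level greater than $l$ iff it shares the first $l+1$ digits with $a$ and $v>a$. It meets the right selector iff it shares the first $l+1$ digits with $a'$ and $v<a'$. These three cases partition the integers in $(a,a')$.
\end{proof}

\paragraph{Items and Matches.}
An \emph{instance} is a set of $O(n)$ red and blue \emph{items}. An item $e$ has an $x$-selector with anchor $x(e)$, a $y$-selector with anchor $y(e)$, and a bit string $z(e)$. All strings $z(e)$ have the same length $O(w)$. A red item $r$ also has an integer \emph{threshold} $\theta(r)$ between $0$ and this length. A \emph{site} is a pair $(i,j)$ with $0\le i,j<h$. A blue item $b$ and a red item $r$ \emph{match at} $(i,j)$ if their $x$-selectors meet at level $i$, their $y$-selectors meet at level $j$, and
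\[
z(b)<z(r),\qquad \lcp(z(b),z(r))\ge\theta(r).
\]
A \emph{match} is such a pair of items together with the site.

\begin{lemma}
\label{lem:reduce}
In $O(n\log n)$ time and $O(n)$ space we can construct
\begin{description}
\item[(a)] $O(1)$ instances, in which every item is labeled by a box, such that passing from items to their labels is a bijection between the matches and the intersecting pairs;
\item[(b)] $O(1)$ instances, in which all thresholds are $0$, such that the number of intersecting pairs is a sum of their numbers of matches with known signs.
\end{description}
\end{lemma}
\begin{proof}
On each axis we sort the $2n$ endpoints of the boxes, placing lower endpoints before upper endpoints in case of ties, and replace every endpoint by its rank. This preserves all intersections and makes the endpoints distinct. Now the projections of two different boxes onto an axis intersect iff the lower endpoint of one of them lies strictly inside the other, and this cannot hold in both directions. For a box paired with itself it holds in neither direction.

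For each of the three axes we choose one of the sides $\cA$, $\cB$ to contribute its lower endpoints, as values; the other side contributes its open intervals. An intersecting pair satisfies the three resulting containments for exactly one of the eight choices, and any other pair satisfies them for no choice. Fix a choice. For every box of each side we create one item for every combination of one of its $x$-selectors and one of its $y$-selectors. The side that contributes $z$-intervals is red and the other side is blue. By Lemma~\ref{lem:selector}, if two boxes satisfy the containments in $x$ and $y$, then there is exactly one pair of their items and one site at which both selectors meet. Otherwise there is none.

It remains to express the containment $a<v<a'$ on the $z$-axis. Let $\ell=\lcp(a,a')$. The containment holds iff one of the two mutually exclusive conditions
\[
v<a' \text{ and } \lcp(v,a')\ge \ell+1,\qquad\qquad
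v>a \text{ and } \lcp(v,a)\ge \ell+1
\]
holds. We make one instance with $z(b)=v$, $z(r)=a'$ and $\theta(r)=\ell+1$. We make a second instance with the same thresholds, in which $z(b)$ and $z(r)$ are the bitwise complements of $v$ and $a$. This proves (a).

For (b) we use the identity of indicators $[a<v<a']=[v<a']-[v<a+1]$. Its two terms correspond to the instances with $z(b)=v$, $\theta(r)=0$, and $z(r)=a'$ or $z(r)=a+1$.
\end{proof}

\paragraph{Orders and Gaps.}
From now on we consider one instance. We number its items by increasing $z(e)$, with red items before blue items in case of ties. For $0\le p,q\le sh$, the order $\Pi(p,q)$ sorts the items by the first $p$ bits of $x(e)$, then by the first $q$ bits of $y(e)$, and then by their numbers. With respect to this order we define
\[
\gap(e,e')=\begin{cases}
-2 & \text{if the $p$-bit prefixes of $x(e)$ and $x(e')$ differ},\\
-1 & \text{if they agree, but the $q$-bit prefixes of $y(e)$ and $y(e')$ differ},\\
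\lcp(z(e),z(e')) & \text{otherwise}.
\end{cases}
\]
Think of an item as a string whose first two letters are the two prefixes and whose remaining letters are the bits of $z(e)$. These strings appear in $\Pi(p,q)$ in lexicographic order, and $\gap(e,e')+2$ is the length of their longest common prefix. Hence, whenever $e$, $e'$, $e''$ appear in this order,
\begin{equation}
\label{eq:min}
\gap(e,e'')=\min(\gap(e,e'),\gap(e',e'')).
\end{equation}
The \emph{gap of an item} is its gap to the preceding item, or $-2$ for the first item.

The \emph{order of the site} $(i,j)$ is $\Pi(si,sj)$. The \emph{footprint} $F(e)$ of an item at this site is the product of the interval $I_i$ of its $x$-selector and the interval $I_j$ of its $y$-selector. There are at most $\beta^{4}=O(\sqrt w)$ possible footprints. Since thresholds are non-negative, the definition of a match takes the following form:
\begin{equation}
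\label{eq:match}
\text{$b$ and $r$ match at a site}\iff
\text{$b$ precedes $r$, \ $\gap(b,r)\ge\theta(r)$, \ and $F(b)\cap F(r)\neq\emptyset$.}
\end{equation}
By \eqref{eq:min} and \eqref{eq:match}, the positions of the matching items are determined by the colors, thresholds, footprints and gaps. These take $O(\log w)$ bits per item.

\section{Traversing the Grid}
\label{sec:traverse}
In this section we produce the $O(\log w)$ bits per item for all $h^2$ sites in $O(nw)$ total time.

\paragraph{Packed Sequences.}
A \emph{record} is a string of $c\lceil\log_2 w\rceil$ bits, for a sufficiently large constant $c$. Sequences of records are stored contiguously, so that $m$ records occupy $O(1+m\log w/w)$ words.

A \emph{scanner} is a deterministic automaton with $O(1)$ input sequences, $O(1)$ output sequences, and a state of $O(\sqrt w\log w)$ bits. Every input is read in a fixed direction, either from left to right or from right to left. In one step the scanner inspects its state and the current record (or the end marker) of every input. Then it changes its state, advances each input by at most one record, and appends at most one record to each output. A step must be computable in $w^{O(1)}$ time. We use $O(1)$ different scanners; small parameters, such as the current site, are passed in the initial state. The following standard fact is proved in Section~\ref{sec:scan}.

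\begin{lemma}
\label{lem:scan}
After preprocessing in $o(n)$ time and space, any run of a scanner that has $m$ steps can be executed in $O(1+m\log w/w)$ time.
\end{lemma}

A \emph{listing} in the order $\Pi$ is a sequence of $O(n)$ records that consists of one non-empty \emph{block} for every item, arranged according to $\Pi$. The first record of every block is flagged. Until Section~\ref{sec:report} all blocks have constant length.

\paragraph{Moving to a Neighboring Site.}
To pass from one site to the next we need only the gaps and one digit of every item.

\begin{lemma}
\label{lem:move}
Suppose that we are given a listing and the sequence of gaps, both in the order of the site $(i,j)$.
\begin{description}
\item[(x-move)] Given also the digits $x(e)_i$ in this order, we can compute the listing and the gaps in the order of $(i+1,j)$.
\item[(y-move)] Given also the digits $y(e)_j$ in this order, we can compute the listing and the gaps in the order of $(i,j+1)$.
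\end{description}
Either move takes $O(n\log^2w/w)$ time.
\end{lemma}
\begin{proof}
With one scan we put in front of every block a header that holds the gap and the digit of its item. Then we perform $s$ rounds. A round of an x-move passes from $\Pi(p,q)$ to $\Pi(p+1,q)$, and a round of a y-move passes from $\Pi(p,q)$ to $\Pi(p,q+1)$. The bit by which the prefix of an item is extended belongs to the digit in its header; we call it the bit of the item. A last scan separates the gaps from the listing. Since $s=O(\log w)$, by Lemma~\ref{lem:scan} it suffices to implement a round by two scanners that make $O(n)$ steps.

Let $\kappa=-2$ for an x-move and $\kappa=-1$ for a y-move. We cut the sequence into \emph{runs} by starting a new run at every item whose gap is at most $\kappa$. In an x-move a run consists of all items with a given $x$-prefix. In a y-move it consists of all items with a given pair of prefixes. In both cases the new order keeps the runs in place. Inside a run it lists the items with bit $0$ and then the items with bit $1$, each in their old order.

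The first scanner copies every block, with its header, to the output $S_0$ or $S_1$ according to its bit. When a run begins, it first writes to both outputs a separator that holds the gap of the first item of the run. The scanner also keeps two registers $\mu_0$ and $\mu_1$, initially $+\infty$. On reading an item with gap $g$ and bit $t$, it replaces each register by its minimum with $g$, writes $\mu_t$ into the gap field of the copied header, and resets $\mu_t$ to $+\infty$.

The second scanner processes the runs one by one. It reads the two separators of a run, copies the part of the run that lies in $S_0$, and then copies the part that lies in $S_1$. The first item that it copies receives the gap stored in the separator. If both parts are non-empty, the first item of the second part receives the gap $\kappa$.

The blocks are now in the new order, and we check the new gap of an item $e$.
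\begin{itemize}
\item If $e$ is first in its run, then its predecessor, if any, lies in the previous run. The gap between items of two different runs depends only on the runs and is not changed by the round. So the value in the separator is correct.
\item If $e$ has bit $1$ and follows an item with bit $0$ from the same run, then the extended prefixes differ in the new bit, and the gap is $\kappa$.
\item Otherwise the new predecessor $e'$ of $e$ is the previous item of the same run with the same bit. By \eqref{eq:min}, the first scanner has stored the old value of $\gap(e',e)$ in the header of $e$. The prefix that was extended is still the same for $e'$ and $e$, so the old value equals the new one.\qedhere
\end{itemize}
\end{proof}

\paragraph{The Traversal.}
We associate four sequences with the site $(i,j)$. Each has one record per item and is arranged in the order of the site:
\begin{itemize}
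\item $X_{i,j}$ holds the digit $x(e)_i$ and the interval $I_i$ of the $x$-selector;
\item $Y_{i,j}$ holds the digit $y(e)_j$ and the interval $I_j$ of the $y$-selector;
\item $Z_{i,j}$ holds the color and, for a red item, the threshold;
\item $G_{i,j}$ holds the gap.
\end{itemize}
The record of an item in $X_{i,j}$ does not depend on $j$, and its record in $Y_{i,j}$ does not depend on $i$. Therefore each of these two sequences supplies the digits that are needed to move the other one:
\[
X_{i,j}\ \xrightarrow{\ \text{y-move with the digits in }Y_{i,j}\ }\ X_{i,j+1},
\qquad
Y_{i,j}\ \xrightarrow{\ \text{x-move with the digits in }X_{i,j}\ }\ Y_{i+1,j}.
\]
We call the sites $(i,0),\ldots,(i,h-1)$ the $i$-th \emph{row}.

\begin{lemma}
\label{lem:traverse}
In $O(n\log n)$ time and $O(n)$ space we can visit all sites, row by row, so that the four sequences of a site are available when it is visited. Within the same bounds we can carry one additional listing along each row. This listing may be modified at every site, as long as its length remains $O(n)$.
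\end{lemma}
\begin{proof}
The sequences of any single site can be computed directly in $O(n)$ time: we radix sort the items into the order of the site and write the records one at a time. We use this method to compute $Y_{0,j}$ for all $j$ at the beginning, and to compute $X_{i,0}$, $Z_{i,0}$ and $G_{i,0}$ when row $i$ starts. The total cost is $O(nh)$.

When row $i$ starts, the sequences $Y_{i,0},\ldots,Y_{i,h-1}$ are in memory. Suppose that we have visited the site $(i,j)$. If $j<h-1$, then we apply a y-move to $X_{i,j}$, $Z_{i,j}$ and the additional listing. This gives $X_{i,j+1}$, $Z_{i,j+1}$ and $G_{i,j+1}$, so all four sequences of the next site are available. If $i<h-1$, then we also apply an x-move to $Y_{i,j}$ and keep the result $Y_{i+1,j}$ for the next row. After both moves the sequences of $(i,j)$ are discarded.

By Lemma~\ref{lem:move}, all moves together take $O(h^2\cdot n\log^2w/w)=O(nw)$ time. At any moment we store $h+O(1)$ sequences of $O(n\log w/w)$ words each, which is $O(n)$ words.
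\end{proof}

\section{Detection and Counting}
\label{sec:detect}
An item is \emph{active} at a site if it takes part in a match at this site. We can recognize the active items without knowing their identities.

\begin{lemma}
\label{lem:active}
Given the four sequences of a site, we can compute in $O(n\log w/w)$ time a sequence that indicates, in the order of the site, which items are active.
\end{lemma}
\begin{proof}
We use two scanners. Each keeps one register of $O(\log w)$ bits for each of the $O(\sqrt w)$ footprints.

The first scanner moves from left to right and finds the active red items. When it examines an item $e$, its register $m_F$ equals $\gap(b,e)$, where $b$ is the last blue item before $e$ with footprint $F$; if there is no such item, then $m_F=-2$. Initially all registers are $-2$. On arriving at an item with gap $g$ the scanner replaces every $m_F$ by $\min(m_F,g)$, and on leaving a blue item $b$ it sets $m_{F(b)}=+\infty$. By \eqref{eq:min}, this maintains the invariant. Also by \eqref{eq:min}, no earlier blue item with footprint $F$ has a larger gap to $e$ than the last one. Hence by \eqref{eq:match} a red item $r$ is active iff $m_F\ge\theta(r)$ for some $F$ that intersects $F(r)$.

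The second scanner moves from right to left and finds the active blue items. We say that a red item $r$ \emph{reaches} an earlier item $e$ if $\gap(e,r)\ge\theta(r)$. When the scanner examines $e$, its register $t_F$ equals the smallest threshold of a red item with footprint $F$ that reaches $e$, or $+\infty$ if there is none. By \eqref{eq:match}, a blue item $b$ is active iff $t_F$ is finite for some $F$ that intersects $F(b)$.

Initially all $t_F$ are $+\infty$. Let $g$ be the gap of the current item $e$. By \eqref{eq:min}, a red item $r$ reaches the predecessor of $e$ iff $\theta(r)\le g$ and, in addition, $r$ reaches $e$ or equals $e$. Accordingly, if $e$ is red, the scanner first replaces $t_{F(e)}$ by $\min(t_{F(e)},\theta(e))$. Then it sets to $+\infty$ every register that exceeds $g$. This is correct: if the smallest threshold in a set exceeds $g$, then all members of the set are lost, and otherwise the smallest one survives.

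A third scan combines the two outputs, reading the second one backwards. The time bound follows from Lemma~\ref{lem:scan}.
\end{proof}

\paragraph{Detection.}
We traverse each instance of Lemma~\ref{lem:reduce}(a). The additional listing stores one bit per item, which tells whether the item has been active at some site of the current row. We update it at every site with Lemma~\ref{lem:active} and one more scan. At the last site of a row we radix sort the items into the order of this site, read the bits, and mark the boxes of the items whose bit is set. A box is marked iff it belongs to an intersecting pair. The time spent in addition to the traversal is $O(h^2n\log w/w+hn)=O(nw)$.

\paragraph{Counting.}
For counting we traverse the instances of Lemma~\ref{lem:reduce}(b) and apply the next lemma at every site. This adds $O(h^2n\log w/w)=O(nw)$ time.

\begin{lemma}
\label{lem:count}
Suppose that all red items have the same threshold $\theta$. Given the four sequences of a site, we can count the matches at this site in $O(n\log w/w)$ time.
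\end{lemma}
\begin{proof}
We start a new \emph{group} at every item whose gap is less than $\theta$. By \eqref{eq:min} and \eqref{eq:match}, $b$ and $r$ match iff they lie in the same group, $b$ precedes $r$, and their footprints intersect. Independently of the groups, we cut the sequence into \emph{chunks} of $w^2$ items; the last chunk may be shorter.

While a scanner reads a chunk, it maintains the following values for the part read so far: a flag that tells whether a group has started in the chunk; for every $F$, the number $u_F$ of blue items with footprint $F$ that lie in the chunk and in the current group; for every $F$, the number $v_F$ of red items with footprint $F$ that precede the first start of a group in the chunk; and the number $M$ of matches with both items in the chunk. At the start of a group all $u_F$ are reset to $0$. A red item $r$ increases $M$ by the sum of $u_F$ over all $F$ that intersect $F(r)$. All these values, and the position in the chunk, are at most $w^4$, so they fit into the state. At the end of a chunk the scanner writes them out and resets them. It makes $O(n)$ steps.

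We then process the chunk summaries with ordinary arithmetic. Let $U_F$ be the number of blue items with footprint $F$ that lie in the earlier chunks and belong to the group of the last item of these chunks; initially $U_F=0$. The number of matches whose red item lies in the current chunk is
\[
M+\sum_{F\cap F'\neq\emptyset}U_F\,v_{F'} .
\]
Afterwards $U_F$ becomes $u_F$ if the flag is set, and $U_F+u_F$ otherwise. There are $O(w)$ pairs of footprints, so this phase takes $O(w(1+n/w^2))=O(n/w)$ time.
\end{proof}

\begin{theorem}
\label{thm:count}
For $n$ axis-parallel boxes in $\R^3$, we can compute the number of intersecting pairs, and find all boxes that belong to an intersecting pair, in $O(n\log n)$ time and $O(n)$ space. In particular, $n$ offline range emptiness queries on $n$ points in $\R^3$ can be answered within these bounds.
\end{theorem}

\section{Reporting in Three Dimensions}
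\label{sec:report}
Lemma~\ref{lem:active} gives the positions of the active items. Once we know which items occupy these positions, the matches are easy to report. The following lemma is proved in Section~\ref{sec:explicit}.

\begin{lemma}
\label{lem:explicit}
Suppose that we are given the numbers of $m$ items, sorted in the order of a site. We can report all $m'$ matches among these items at this site in $O(1+m+m')$ time and $O(m+w)$ space, using universal tables that are built in $o(n)$ time.
\end{lemma}

Positions can be translated into item numbers by one radix sort. This costs $O(n)$ time however few items are active, so we cannot afford it at every site. We therefore postpone the translation until it can serve at least $n$ requests, or until the row ends.

\paragraph{Tokens.}
We traverse each instance of Lemma~\ref{lem:reduce}(a) with an additional listing $T$. The block of an item in $T$ consists of a dummy record followed by zero or more \emph{tokens}. In row $i$, a token with value $j$ says that the item is active at $(i,j)$ and that the matches at this site have not been reported yet. A token fits into one record. When a row starts, $T$ contains no tokens.

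At the site $(i,j)$ we find the active items with Lemma~\ref{lem:active}, and one scan appends the token $j$ to their blocks. We also count the new tokens, using one table look-up for every $\Theta(w/\log w)$ indicators. If $T$ now contains at least $n$ tokens, or if $j=h-1$, then we \emph{flush} $T$ as described below. A site adds at most one token per item. Hence $T$ always has $O(n)$ records, as required by Lemma~\ref{lem:traverse}. In particular, the cost of a move does not depend on how long the tokens have been traveling.

\paragraph{Flushing.}
We radix sort all items into the order of the current site. The $t$-th block of $T$ belongs to the $t$-th item in this order. Reading $T$ one record at a time, we obtain a pair $(j',e)$ for every token $j'$ of every item $e$. Next we radix sort these pairs by $j'$, then by the first $i$ digits of $x(e)$, then by the first $j'$ digits of $y(e)$, and then by the number of $e$. All tokens of a site are created at the same time and are flushed at the same time. Thus, for every $j'$ that occurs, we get the complete list of the items active at $(i,j')$, in the order of that site. We report their matches with Lemma~\ref{lem:explicit} and output the corresponding pairs of boxes. Finally we remove all tokens from $T$.

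Both items of a match are active at its site, and every token is flushed exactly once. Hence every match is reported exactly once, and by Lemma~\ref{lem:reduce}(a) so is every intersecting pair.

Now we bound the running time for an instance with $K$ matches. Apart from the flushes, we spend $O(n\log n)$ time by Lemmas~\ref{lem:traverse} and~\ref{lem:active}. Every token can be charged to a match of its item at its site, and a match is charged at most twice. So at most $2K$ tokens are created. A flush either ends a row or removes at least $n$ tokens; therefore there are at most $h+2K/n$ flushes. A flush uses $O(n)$ space and takes $O(n)$ time plus $O(1)$ time per reported match. All flushes together take $O(nh+K)$ time. Summing over the $O(1)$ instances, we obtain our main result.

\begin{theorem}
\label{thm:report}
All $k$ intersecting pairs among $n$ axis-parallel boxes in $\R^3$ can be reported deterministically in $O(n\log n+k)$ time and $O(n)$ space. In particular, $n$ offline orthogonal range reporting queries on $n$ points in $\R^3$ can be answered within these bounds, where $k$ is the total size of the answers.
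\end{theorem}

\section{Higher Dimensions}
\label{sec:higher}
Let $d>3$. We single out three axes $x$, $y$, $z$ and call the other $d-3$ axes \emph{extra}. In the proof of Lemma~\ref{lem:reduce} we treat every extra axis in the same way as $x$ and $y$. There are $2^d$ choices of sides, and a box gives rise to at most $2^{d-1}$ items on each side. An item now has $d-1$ selectors, and a match specifies a level for each of them.

We go through the $h^{d-3}$ possible tuples of levels $(i_1,\ldots,i_{d-3})$ on the extra axes, one tuple at a time. For a fixed tuple, the extra selectors of two items meet at these levels iff certain prefixes of their anchors agree and certain intervals intersect. Both conditions can be absorbed into an instance of the kind considered above.

For the prefixes, we concatenate the first $i_t$ digits of the $t$-th extra anchor of $e$, for $t=1,\ldots,d-3$, and put the result in front of $z(e)$. The added string has the same length $\Lambda=s(i_1+\cdots+i_{d-3})=O(w)$ for all items. We add $\Lambda$ to every threshold. The new strings satisfy $z(b)<z(r)$ and $\lcp(z(b),z(r))\ge\theta(r)$ iff the extra prefixes agree and the old strings satisfied the old conditions. If all thresholds were equal, then they remain equal, as needed for Lemma~\ref{lem:count}.

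For the intervals, we store the interval $I_{i_t}$ of the $t$-th extra selector in the record of the item in $Z_{i,j}$. These intervals do not depend on $(i,j)$ and take $O(\log w)$ bits. We redefine the footprint as the product of all $d-1$ intervals. Then \eqref{eq:match} again describes the matches. By the choice of $s$, there are at most $\beta^{2(d-1)}=O(\sqrt w)$ footprints. Our algorithms use no other property of footprints, apart from a constant-time intersection test.

The modified instance is built and numbered in $O(n)$ time. Sections~\ref{sec:traverse}--\ref{sec:report} apply to it without change, and every match belongs to exactly one tuple. The working space is reused from one tuple to the next.

\begin{theorem}
\label{thm:higher}
For every fixed $d\ge3$, all $k$ intersecting pairs among $n$ axis-parallel boxes in $\R^d$ can be reported deterministically in $O(n\log n\,(\log n/\log\log n)^{d-3}+k)$ time and $O(n)$ space. The counting and detection problems can be solved within the same bounds, without the term $k$.
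\end{theorem}

\appendix
\section{Proof of Lemma~\ref{lem:scan}}
\label{sec:scan}
Let $\tau=\lfloor\delta w/\log_2 w\rfloor$ for a constant $\delta>0$. The state has $o(w)$ bits and there are $O(1)$ inputs. Hence we can choose $\delta$ so that the state and the next $\tau$ records of every input take at most $w/2$ bits together. If fewer than $\tau$ records of an input remain, we fill the missing positions with end markers.

These bits determine the next $\tau$ steps of the scanner, or all remaining steps if it halts earlier. For each of their $O(\sqrt n)$ possible values we tabulate the resulting state, the number of records consumed from each input, and the at most $\tau$ records appended to each output. An entry has $O(w)$ bits, and the table is built in $\sqrt n\,w^{O(1)}=o(n)$ time. Extracting $\tau$ consecutive records from a packed sequence, and appending at most $\tau$ records to one, take $O(1)$ shifts and Boolean operations. Therefore $m$ steps are executed in $O(1+m/\tau)$ time.\qed

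\section{Proof of Lemma~\ref{lem:explicit}}
\label{sec:explicit}
Since the items are known by their numbers, we can compute the footprint of an item and the gap of any two items in $O(1)$ time. We read the items from left to right. For every footprint $F$ we keep a linked list of the blue items with footprint $F$ read so far, the most recent one first. We also keep a sequence $Q$ of the footprints whose lists are non-empty, ordered by the positions of the heads of their lists, again with the most recent one first.

The sequence $Q$ has $O(\sqrt w\log w)=o(w)$ bits. With tables of size $2^{o(w)}=o(n)$ we can perform each of the following operations in $O(1)$ time: test whether a footprint occurs in $Q$, move or insert a footprint at the front of $Q$, and extract the subsequence of the footprints that intersect a given one. Initially $Q$ is empty. A list is initialized when its footprint first enters $Q$, so the start takes $O(1)$ time.

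When we read a blue item $b$, we put it at the head of the list of $F(b)$ and bring $F(b)$ to the front of $Q$. When we read a red item $r$, we extract from $Q$ the footprints that intersect $F(r)$ and consider them in order. For each of them we walk down its list and report the items $b$ as long as $\gap(b,r)\ge\theta(r)$. If already the head of a list fails this test, then we are done with $r$.

By \eqref{eq:min}, if an item fails the test, then all earlier items fail it as well. Hence we lose no match by abandoning a list at its first failure. If the head of a list fails, then all items in the remaining lists precede this head, so they fail too. By \eqref{eq:match} we report exactly the matches of $r$. Every list that we visit, except possibly the last one, yields a match. Thus $r$ is processed in $O(1)$ time plus $O(1)$ time per match.\qed

\end{document}
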